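# On the dimension of harmonic measure on conformal repellers

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction and main results
2. Leaves of codimension greater than one. Proof of Theorem 1.9
3. Leaves of codimension at most one. Proof of Theorem 1.10
4. The drop of dimension. Proof of Theorem 1.11

## 1. Introduction and main results

### 1.1. Introduction, outline of the results and plan of the paper

In 1985 N. Makarov [Ma] proved that the harmonic measure of a simply connected plane domain has dimension one, however large the boundary may be. In the same year L. Carleson [C] applied ergodic theory to the complements of self-similar Cantor sets and found that there the dimension is less than one. P. Jones and T. Wolff [JW] later showed that it is at most one for every plane domain. When the boundary has dimension less than one, the natural comparison is with the dimension of the boundary itself.

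Let $U\subset\mathbb C$ be a bounded simply connected domain. Let $g_1,\dots,g_d:U\to U$, $d\ge2$, be univalent functions whose images have disjoint closures contained in $U$. The nonempty compact set $J=\bigcup g_i(J)$ is called a *Cantor repeller*. Let $\omega$ be the harmonic measure of its complement. We write $\dim\omega$ for the least Hausdorff dimension of a Borel set carrying $\omega$. Volberg's conjecture (see [V2], and [NV] for a more recent discussion) predicts a positive answer to the following question: *does every Cantor repeller satisfy $\dim\omega<\dim J$?*

The answer is known to be positive in these cases:

- $\dim J\ge1$, since $\dim\omega<1$ (Carleson [C], Makarov and Volberg [MV]);
- the maps $g_i$ are affine ([MV], [V1], [UZ]);
- $J$ lies on a line (Volberg [V2]) or on a real-analytic curve (Urbański and Zdunik [UZ]);
- $J$ is the Julia set of a polynomial (Zdunik [Z]).

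To the best of our knowledge, the general case has remained open.

The question also makes sense for Ahlfors regular sets of dimension $\delta>n-2$ in $\mathbb R^n$. Batakis [Ba] treated certain sets of Cantor type. Azzam [Az] proved the strict inequality for uniformly non-flat sets with $\delta\ge n-1$. Tolsa [T] proved it for subsets of a $C^1$ hypersurface with $n-\frac32\le\delta<n-1$. On the other hand, David, Jeznach and Julia [DJJ] constructed regular Cantor sets in the plane whose harmonic measure is comparable to Hausdorff measure. So regularity alone cannot prove the conjecture.

We prove the conjecture (Corollary 1.7). It follows from the principal result, Theorem 1.6, which holds in every dimension and does not assume total disconnectedness: *on a non-polar conformally self-similar set the dimension of harmonic measure drops, unless the set is a real-analytic hypersurface near one of its points.* This covers self-conformal sets with the open set condition and limit sets of convex cocompact Kleinian groups. The essential new case is that of nonlinear maps with $n-2<\delta<n-1$.

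The proof rests on an idea from Glutsyuk's paper on horospheres in dynamical laminations [G, Section 2]. He works in the linearizing coordinate of a repelling fixed point, attaches a conformal map $g$ to each homoclinic orbit, and studies the *basic cocycle* $-\ln|g'|$. He uses three properties:

- the cocycles add when orbits are concatenated;
- they are analytic, and the analytic hull of the homoclinic orbits is a line or the plane;
- if all of them are constant, the maps $g$ are affine, extend to the whole leaf, and force the dynamics to be exceptional.

From these he derives a density theorem for the *values* of the cocycles. We derive a counterpart for *jets*: suitable exponentials of the cocycles span the jets of every order (Lemma 2.3).

If the dimension does not drop, a blow-up of the Green function gives a nonnegative potential of Hausdorff measure that vanishes on the linearized set. Its pullbacks are potentials of Hausdorff measure weighted by those exponentials. The abundance of jets then shows that the integral of the potential along a chord of the set is unchanged when the kernel is squeezed along the chord. Squeezing to the limit makes the integral zero, so the chord lies in the set.

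Subsections 1.2–1.4 contain the background, and the results are stated in 1.5. Section 2 is the main part of the proof. Sections 3 and 4 adapt known arguments, which are credited there.

### 1.2. Background material 1: conformally self-similar sets

Throughout, $n\ge2$ and $\mathbb R^2=\mathbb C$. A *conformal map* of a domain is an injective holomorphic function if $n=2$, and a Möbius transformation with no pole in the domain if $n\ge3$. We write $|g'|$ for the dilation factor of its differential $Dg$. Hausdorff measure transforms by the rule
$$\mathcal H^\delta(g(X))=\int_X|g'|^\delta\,d\mathcal H^\delta .$$
A uniformly bounded sequence of conformal maps of a ball, with $|g'|$ bounded below at the center, has a subsequence converging locally uniformly, with derivatives, to a conformal map.

**Definition 1.1.** A closed set $X\subset\mathbb R^n$ is *$\delta$-regular* if
$$C^{-1}r^\delta\le\mathcal H^\delta(X\cap B(x,r))\le Cr^\delta\quad\text{for all }x\in X,\ 0<r<\operatorname{diam}X .$$

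**Definition 1.2.** An infinite compact $\delta$-regular set $J$ is *conformally self-similar* if there are a ball $D$ with center $a_0\in J$ and a constant $c>0$ with the following property. For all $x\in J$ and $0<r\le1$ there is a conformal map
$$g:D\to B(x,r),\qquad g^{-1}(J)=J\cap D,\qquad |g'(a_0)|\ge cr. \tag{1.1}$$

**Example 1.3.** The following sets are conformally self-similar.

(a) Cantor repellers. They are regular [PU]. Compositions of the $g_i$ give (1.1), by Koebe's distortion theorem.

(b) Attractors of finite conformal iterated function systems with the open set condition, other than points. They are regular [MU]. The open set can be chosen to meet the attractor [PRSS]. Take $D$ inside it and again use compositions of the generators.

(c) Limit sets of non-elementary convex cocompact groups of Möbius transformations, when they omit $\infty$. They are regular [S]. Every small ball centered on the limit set is sent with bounded distortion to a ball of definite size by an element of the group. By minimality and compactness, each such large ball contains one of finitely many images of a fixed ball $D$.

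### 1.3. Background material 2: potentials and harmonic measure

We always assume $\delta>n-2$, since regular sets of smaller or equal dimension are polar. Set
$$\alpha=\delta-n+2>0,\qquad s=\delta-\tfrac{n-2}2 .$$
Let $E$ be the fundamental solution of the Laplacian: $E(x)=\frac1{2\pi}\ln|x|$ for $n=2$, and $E(x)=-c_n|x|^{2-n}$ for $n\ge3$.

Let $\Omega$ be a component of the complement of a compact $\delta$-regular set $J$. Let $\omega$ and $G$ be its harmonic measure and Green function with pole $p\in\Omega$. By Wiener's criterion, $G$ extended by zero is continuous away from $p$. There it is subharmonic and satisfies $\Delta G=\omega$. The null sets of $\omega$ in $J$ do not depend on $p$.

**Proposition 1.4.**

(a) *Let $X$ be $\delta$-regular, $x\in X$ and $r<\operatorname{diam}X$. Let $u\ge0$ be subharmonic near $\overline{B(x,r)}$ and vanish on $X$. Then*
$$\sup_{B(x,r/2)}u\le Cr^{2-n}\,\Delta u(B(x,r)),$$
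*where $C$ depends only on $n$, $\delta$ and the regularity constant.*

*In (b) and (c), $\nu$ is a positive measure with $\nu(B(x,r))\le C_0r^\delta$ for all balls.*

(b) *If $\alpha<1$, then $\int|E(x-w)-E(-w)|\,d\nu(w)\le C|x|^\alpha$, where $C=C(n,\delta,C_0)$.*

(c) *Let $\nu$ have compact support in a linear subspace $V$. Let $k(x,w)$ be smooth for $x\ne w$, where $x$ ranges over a bounded open subset of $V$, and suppose that*
$$|\partial_x^\gamma k(x,w)|\le C|x-w|^{\,l-|\gamma|+2-n-\alpha/2}\quad\text{for }|\gamma|\le l .$$
*Then $\int k(x,w)\,d\nu(w)$ is of class $C^l$ and may be differentiated $l$ times under the integral sign.*

**Proof.** (a) On $B(x,r)$ write $u=H-P$, where $P\ge0$ is the Green potential of $\Delta u$ and $H\ge u$ is harmonic. On $X$ we have $H=P$. By Fubini's theorem and regularity, the $\mathcal H^\delta$-average of $P$ over $X\cap B(x,r/2)$ is at most $Cr^{2-n}\Delta u(B(x,r))$. Apply Harnack's inequality to $H$.

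(b) For $|w|>2|x|$ the integrand is at most $C|x||w|^{1-n}$. Since $\delta<n-1$, summation over dyadic shells gives $C|x|^\alpha$. For $|w|\le2|x|$, sum over dyadic shells about $0$ and about $x$. When $n=2$, first subtract $\frac1{2\pi}\ln|x|$ from both terms.

(c) Multiply $k$ by a standard smooth cutoff equal to $0$ for $|x-w|<r$ and to $1$ for $|x-w|>2r$. The resulting integral is smooth. Its derivatives of order $|\gamma|\le l$ differ from $\int\partial_x^\gamma k\,d\nu$ by $O(r^{\alpha/2})$, uniformly in $x$. Let $r\to0$. $\square$

In particular, a subharmonic function whose Laplacian has the growth of $\nu$ is continuous.

The *Kelvin transform* by a conformal map $g$ is $g^\#u=|g'|^{(n-2)/2}\,u\circ g$. Conformal covariance of the Laplacian gives
$$\Delta u=R\,\mathcal H^\delta|_{g(X)}\quad\Longrightarrow\quad\Delta(g^\#u)=|g'|^s\,(R\circ g)\,\mathcal H^\delta|_X. \tag{1.2}$$

### 1.4. Background material 3: the leaf of a fixed point and the basic cocycle

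Let $J$ be conformally self-similar. Fix a map $g_0$ as in (1.1) whose image is relatively compact in $D$. Its iterates converge to an attracting fixed point $a\in J$. There is a conformal map $\phi:D\to\mathbb R^n$ such that
$$\phi(a)=0,\qquad\phi\circ g_0=\Lambda^{-1}\circ\phi,\qquad\Lambda=\lambda O,$$
where $\lambda>1$ and $O$ is orthogonal. For $n=2$ it is the Koenigs coordinate. For $n\ge3$ it is a Möbius map sending the repelling fixed point of $g_0$ to infinity. We fix an infinite set $\mathcal N\subset\mathbb N$ along which $O^j\to\mathrm{Id}$.

By the *leaf* we mean $\mathbb R^n$ together with
$$K=\bigcup_{j\ge0}\Lambda^j\phi(J\cap D),\qquad\mu=\mathcal H^\delta|_K .$$
The set $K$ is closed, $\Lambda K=K$, and $K\cap\phi(D)=\phi(J\cap D)$.

Fix a ball $B\Subset\phi(D)$ centered at $0$. Any ball is moved into a small neighborhood of $0$ by a power of $\Lambda^{-1}$. Hence $K$ is $\delta$-regular. For the same reason, with a new constant $c$, for all $x\in K$ and $r>0$ there is a conformal map
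$$g:B\to B(x,r),\qquad g^{-1}(K)=K\cap B,\qquad|g'(0)|\ge cr. \tag{1.3}$$

Let $\mathcal G$ be the semigroup of all conformal maps $g:B\to B$ with $g^{-1}(K)=K\cap B$. It contains the identity and $\Lambda^{-1}$. Its elements play the role of the maps attached to homoclinic orbits in [G]. By (1.3),
$$\{g(0):g\in\mathcal G\}\ \text{ is dense in }K\cap B. \tag{1.4}$$
The *basic cocycle* of $g\in\mathcal G$ is $\beta_g=-\ln|g'|$. We use its exponential, which is real-analytic:
$$R_g=e^{-s\beta_g}=|g'|^s,\qquad R_{g_1\circ g}=R_g\cdot(R_{g_1}\circ g). \tag{1.5}$$

**Definition 1.5.** An *equilibrium potential* of the leaf is a continuous function $\tau\ge0$ on $\mathbb R^n$ with $\tau|_K=0$ and $\Delta\tau=\mu$.

By Proposition 1.4(a), such a function satisfies
$$0\le\tau(x)\le C\operatorname{dist}(x,K)^\alpha. \tag{1.6}$$

### 1.5. Main results

**Theorem 1.6.** *Let $J\subset\mathbb R^n$, $n\ge2$, be a conformally self-similar set of dimension $\delta>n-2$. Suppose that there is no point of $J$ near which $J$ coincides with a real-analytic hypersurface. Then there is $\eta>0$ such that the harmonic measure of every component of $\mathbb R^n\setminus J$ satisfies*
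$$\dim\omega\le\delta-\eta .$$

The exception is necessary. If $J$ is a real-analytic hypersurface near a point, then $\delta=n-1$, and the harmonic measure of an adjacent component is equivalent to area there.

**Corollary 1.7.** *Every Cantor repeller $J\subset\mathbb C$ satisfies $\dim\omega<\dim J$. In particular, $\omega$ is singular with respect to the Hausdorff measure of $J$.*

**Corollary 1.8.** *Let $J\subset\mathbb R^n$ be the limit set of a convex cocompact group of Möbius transformations, with $\dim J>n-2$. Unless $J$ is a round $(n-1)$-sphere, $\dim\omega<\dim J$ for every complementary component.*

**Proof of the corollaries.** Apply Example 1.3 and Theorem 1.6. A Cantor set contains no arc. Suppose that a limit set is a hypersurface near some point. Choose a loxodromic fixed point in that piece and send the other fixed point to infinity. The limit set becomes invariant under an expanding similarity, so its finite part equals the tangent hyperplane at the fixed point. $\square$

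We deduce Theorem 1.6 from three statements about the leaf. They are proved in Sections 2, 3 and 4 respectively.

**Theorem 1.9.** *If $n-2<\delta<n-1$, the leaf has no equilibrium potential.*

**Theorem 1.10.** *If $\delta\ge n-1$ and the leaf has an equilibrium potential, then $K\cap B$ is a real-analytic hypersurface.*

**Theorem 1.11.** *If the leaf has no equilibrium potential, the conclusion of Theorem 1.6 holds.*

**Proof of Theorem 1.6.** The chart $\phi$ identifies $J$ near $a$ with $K$ near $0$. So $K\cap B$ is not a real-analytic hypersurface. By Theorems 1.9 and 1.10 there is no equilibrium potential, and Theorem 1.11 applies. $\square$

## 2. Leaves of codimension greater than one. Proof of Theorem 1.9

### 2.1. The plan of the proof of Theorem 1.9

Throughout this section $0<\alpha<1$, and we assume that an equilibrium potential $\tau$ exists. Then
$$\tau(x)=\int\big(E(x-w)-E(-w)\big)\,d\mu(w). \tag{2.1}$$
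Indeed, the difference of the two sides is harmonic. It is $O(|x|^\alpha)$ by (1.6) and Proposition 1.4(b), so it vanishes.

A closed set of zero $\mathcal H^{n-1}$-measure has connected complement. Since $\tau\not\equiv0$, the minimum principle gives
$$\tau>0\ \text{ on }\mathbb R^n\setminus K. \tag{2.2}$$

Let $V$ be the linear span of $K$. It is $O$-invariant. Since $\delta>n-2$, it is either $\mathbb R^n$ or a hyperplane. The first two lemmas are the counterparts of the description of the analytic hull and of the nonconstancy of the cocycle in [G].

**Lemma 2.1.** *Let $v$ be a $C^l$ function on an open subset of $V\cap B$, vanishing on $K$. Then its derivatives of order at most $l$ vanish on $K$. In particular, a real-analytic function on $V\cap B$ that vanishes on $K$ is zero, and each $g\in\mathcal G$ maps $V\cap B$ into $V$.*

**Lemma 2.2.** *Some $g\in\mathcal G$ is not affine.*

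Let $\mathcal V$ be the real linear span of the restrictions $R_g|_{V\cap B}$, $g\in\mathcal G$.

**Lemma 2.3 (Main Lemma).** *For every $N$, every $N$-jet at $0$ of a function on $V$ is the jet of an element of $\mathcal V$.*

For $l\ge1$, let $\mathcal K_l$ be the span of the functions $P(\partial)(QE)$ on $V\setminus\{0\}$, where $P$ and $Q$ are homogeneous polynomials on $V$ of degrees $l-1$ and $l$. This space is finite-dimensional and invariant under orthogonal maps of $V$. Each $\kappa\in\mathcal K_l$ satisfies
$$\kappa(tw)=t^{3-n}\kappa(w),\qquad t>0, \tag{2.3}$$
up to a linear function of $w$ when $n=2$. For $y\in V$ define the integrated Taylor remainder
$$T_\kappa(y)=\int\big(\kappa(y-w)-\kappa(-w)-\nabla\kappa(-w)\cdot y\big)\,d\mu(w).$$
The second derivatives of $\kappa$ are $O(|w|^{1-n})$, which is $\mu$-integrable at infinity. Together with Proposition 1.4(c), this shows that $T_\kappa\in C^1(V)$ and that it may be differentiated once under the integral sign.

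**Lemma 2.4.** *For all $l\ge1$ and $\kappa\in\mathcal K_l$, the function $T_\kappa$ vanishes on $K$.*

**Lemma 2.5.** *For every $y\in K$, the segment $[0,y]$ lies in $K$.*

The lemmas are proved in this order in 2.2–2.5. In the plane Lemma 2.5 already contradicts $\delta<1$. The following argument works in every dimension.

**Proof of Theorem 1.9 modulo Lemma 2.5.** For $y\in K$ and $t>0$, the points $t\lambda^{-j}\Lambda^jy$ lie in $K$ for large $j$, by the lemma. They tend to $ty$ along $\mathcal N$. Thus $K$ is a cone.

Let $W$ be the set of vectors $v$ with $K+\mathbb Rv=K$. It is a linear subspace contained in $K$. Since $\delta$ is not an integer, $W\ne K$. By (1.4), there is $g\in\mathcal G$ with $g(0)\notin W$.

The radial vector field and the constant fields in $W$ have flows preserving $K$. Their values at $g(0)$ span a space of dimension $\dim W+1$. Let $X$ be the pullback under $g$ of one of these fields, and let $\varphi_t$ be its local flow near $0$. This flow preserves $K$. Along $\mathcal N$,
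$$\Lambda^j\varphi_{t\lambda^{-j}}(\Lambda^{-j}y)\to y+tX(0)\qquad(y\in\mathbb R^n,\ t\in\mathbb R).$$
Hence $X(0)\in W$. So $Dg(0)^{-1}$ sends a space of dimension $\dim W+1$ into $W$, a contradiction. $\square$

### 2.2. The hull of $K$ and nonconstancy of the cocycle. Proof of Lemmas 2.1 and 2.2

**Proof of Lemma 2.1.** Let $g\in\mathcal G$ be such that $x=g(0)$ is in the domain of $v$, and let $y\in K$. For large $j$ the points $g(\Lambda^{-j}y)$ lie in $K$. Along $\mathcal N$,
$$\lambda^j\big(g(\Lambda^{-j}y)-x\big)\to Dg(0)y .$$
Therefore $Dg(0)y\in V$, and $dv(x)$ vanishes on this vector. Since $K$ spans $V$ and $Dg(0)$ is injective, these vectors span $V$. Thus $dv(x)=0$. By (1.4) and continuity, $dv$ vanishes on $K$. Induction gives the first statement.

An analytic function vanishing on $K$ therefore has zero Taylor series at $0$. For the last statement, apply this to $\ell\circ g|_V$, where $\ell$ is a linear form vanishing on $V$. $\square$

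The next proof compares the potential with its pullback and continues the resulting identity analytically. For affine Cantor sets this type of argument goes back to [MV] and [V1].

**Proof of Lemma 2.2.** Suppose that each $g\in\mathcal G$ is affine, and extend it to a similarity of $\mathbb R^n$. By (1.2), the function
$$v=\tau\circ g-|g'|^\alpha\tau$$
is harmonic on $B$. It vanishes on $K\cap B$, hence on $V\cap B$ by Lemma 2.1.

We claim that $v=0$ on $B$. This is clear if $V=\mathbb R^n$. If $V$ is a hyperplane, then $\tau$ is even under reflection in $V$, by (2.1). The similarity $g$ preserves $V$ and so commutes with this reflection. Hence $v$ and its normal derivative both vanish on $V\cap B$, and the claim follows.

The function $v$ is continuous on $\mathbb R^n$ and harmonic on the connected dense set $\mathbb R^n\setminus(K\cup g^{-1}K)$. So $v\equiv0$, and (2.2) gives $g(K)=K$.

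The similarities preserving $K$ form a closed group. It contains the maps $\Lambda^{-j}g\Lambda^j$, which converge along $\mathcal N$ to the linear part of $g$. Hence it contains the translation by $g(0)$. The translation vectors of this group form a closed $\Lambda$-invariant subgroup of $\mathbb R^n$ contained in $K$. By (1.4) this subgroup equals $K$. But a closed subgroup of $\mathbb R^n$ has integer dimension, a contradiction. $\square$

### 2.3. Jets of the basic cocycles. Proof of the Main Lemma 2.3

Suppose that the lemma fails, and let $N$ be the least order at which it does. Since $1\in\mathcal V$, we have $N\ge1$. We first show that all the $R_g$ satisfy one differential equation with constant coefficients. We then show that this contradicts Lemma 2.2.

**Claim 1.** *There is a nonzero homogeneous polynomial $p$ of degree $N$ on $V$ such that $p(\partial)R=0$ for all $R\in\mathcal V$.*

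**Proof.** For $x\in V\cap B$, let $\mathcal W(x)$ be the space of $N$-jets at $x$ of the elements of $\mathcal V$. Let $r$ be the maximum of $\dim\mathcal W(x)$. It is attained wherever a suitable $r\times r$ minor, which is a nonzero analytic function, does not vanish. By Lemma 2.1 and (1.4), it is attained at some point $g(0)$, $g\in\mathcal G$.

By (1.5), the operator $R\mapsto R_g\cdot(R\circ g)$ maps $\mathcal V$ into itself. It induces an isomorphism from jets at $g(0)$ to jets at $0$. Hence $\dim\mathcal W(0)=r$. The spaces $\mathcal W(x)$ therefore form a smooth vector bundle over a ball $B'\subset V$ centered at $0$.

This is a proper subbundle of the bundle of $N$-jets. Take a smooth section of its annihilator that is nonzero at $0$. It is a differential operator
$$L=\sum_{|\gamma|\le N}a_\gamma(x)\partial^\gamma$$
annihilating $\mathcal V$ on $B'$. Its principal part at zero, $p(\partial)=\sum_{|\gamma|=N}a_\gamma(0)\partial^\gamma$, is nonzero by the minimality of $N$.

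Let $L_j$ be the pullback of $L$ under $\Lambda^{-j}$. It annihilates
$$\mathcal V_j=\{R\circ\Lambda^{-j}:R\in\mathcal V\}\subset\mathcal V .$$
The $N$-jets of $\mathcal V_j$ at $x\in B'$ form a space of dimension $\dim\mathcal W(\Lambda^{-j}x)=r$, so they fill $\mathcal W(x)$. Hence $L_j$ annihilates all of $\mathcal V$ on $B'$. Along $\mathcal N$, the coefficients of $\lambda^{-jN}L_j$ converge to those of $p(\partial)$. Thus $p(\partial)R=0$ on $B'$, and on $V\cap B$ by analyticity. $\square$

**Case 1: $n\ge3$.** Take a non-affine $g\in\mathcal G$. By Lemma 2.1 this Möbius map preserves $V\cup\{\infty\}$. So its pole $x_0$ lies in $V$, and $R_g=\mathrm{const}\cdot|x-x_0|^{-2s}$. Claim 1 gives
$$p(\partial)|x|^{-2s}=0\quad\text{on }V\setminus\{0\}.$$
Direct differentiation shows that
$$p(\partial)|x|^{-2s}=|x|^{-2s-2N}\big((-2)^Ns(s+1)\cdots(s+N-1)\,p(x)+|x|^2q(x)\big)$$
for some polynomial $q$. Hence $p=|x|^2p_1$. Next,
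$$\Delta_V|x|^{-2s}=2s(2s+2-\dim V)|x|^{-2s-2},$$
and the coefficient is positive because $2s=n-2+2\alpha$. Therefore $p_1(\partial)|x|^{-2(s+1)}=0$. Repeat the argument with $s+1,s+2,\dots$. It follows that $p$ is divisible by every power of $|x|^2$, which is impossible.

**Case 2: $n=2$.** Here $s=\delta$. Put $b=\delta/2$ if $V=\mathbb C$, and $b=\delta$ if $V$ is a line. For $g\in\mathcal G$, let $h_g$ be a holomorphic branch of $(g')^b$ on $B$.

**Claim 2.** *Each $h_g$ satisfies a nontrivial homogeneous linear differential equation of order at most $N$ with constant coefficients.*

**Proof.** Write $h=h_g$. If $V$ is a line, we may assume $V=\mathbb R$. Then $g'$ is real on $V\cap B$, so $R_g$ is a constant multiple of $h$ there. Claim 1 gives $h^{(N)}=0$.

If $V=\mathbb C$, then $R_g=h\bar h$. Write $p(\partial)=\sum c_j\partial_z^j\partial_{\bar z}^{N-j}$. Claim 1 and comparison of power series give
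$$\sum_{j=0}^Nc_j\,h^{(j)}(z)\,\overline{h^{(N-j)}(w)}=0\qquad(z,w\in B).$$
If $h,h',\dots,h^{(N)}$ were linearly independent, all the $c_j$ would vanish. $\square$

Thus each $h_g$ extends to an entire function. It is either a polynomial of degree less than $N$, or an exponential polynomial of order of growth exactly one.

**Claim 3.** *Some non-affine $g\in\mathcal G$ extends to an entire function.*

**Proof.** Let $g_1\in\mathcal G$ be non-affine. By (1.4), there is $g_2\in\mathcal G$ with $g_1''(g_2(0))\ne0$. By the chain rule, at least one of $g_2$ and $g_1\circ g_2$ has nonzero second derivative at $0$. Call it $g$, and put $h=h_g$. Then $h'(0)\ne0$.

Since $g'=h^{1/b}$, the function $g$ continues analytically along every path avoiding the zeros of $h$. Consider the concatenations $f_j=g\circ\Lambda^{-j}\circ g\in\mathcal G$. They satisfy
$$h(z)\,h(\Lambda^{-j}g(z))=\mathrm{const}_j\cdot h_{f_j}(z).$$
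This identity persists under continuation, and its right-hand side is entire. Suppose that two continuations of $g$ take the values $u_1,u_2$ at the same point. Then $h(\Lambda^{-j}u_1)=h(\Lambda^{-j}u_2)$ for all $j$. As $h$ is injective near $0$, we get $u_1=u_2$.

So $g$ is single-valued. The zeros of $h$ are removable singularities of $g$, because $|g'|=|h|^{1/b}$. $\square$

For this $g$ and its iterates $g^{\circ j}\in\mathcal G$, analytic continuation gives
$$|(g^{\circ j})'|^b=|h_{g^{\circ j}}|\quad\text{on }\mathbb C.$$
Suppose that $h_g$ is a polynomial. Then $g$ is a polynomial of degree at least two. Hence the $h_{g^{\circ j}}$ are polynomials of unbounded degree, contrary to Claim 2.

Otherwise $g$ has order one, and $g\circ g$ has order at most one. Pólya's theorem [P] says that if $F_1,F_2$ are entire, $F_2$ is transcendental and $F_1\circ F_2$ has finite order, then $F_1$ has order zero. This is again a contradiction. Lemma 2.3 is proved. $\square$

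### 2.4. Vanishing of the Taylor remainders. Proof of Lemma 2.4

Let $\chi$ be a smooth function with compact support in $B$, with $0\le\chi\le1$ and $\chi=1$ near $0$. Set $\nu=\chi\mu$.

For $g\in\mathcal G$, the function $g^\#\tau$ vanishes on $K\cap B$. By (1.2) its Laplacian on $B$ is $R_g\mu$. So near $0$ it differs from $E*(R_g\nu)$ by a harmonic function. By linearity,
$$\text{for each }R\in\mathcal V,\ \ E*(R\nu)\text{ agrees on }K\text{ near }0\text{ with a smooth function.} \tag{2.4}$$

Let $Q$ be a homogeneous polynomial of degree $l$ on $V$. By Lemma 2.3, choose $R_1,\dots,R_M\in\mathcal V$ whose $l$-jets form a basis at $0$, and hence at all nearby points $x\in V$. Then there are smooth functions $a_i(x)$ near $0$ such that
$$Q(x-w)=\sum_ia_i(x)R_i(w)+\rho(x,w),\qquad w\in V\cap B,$$
where $\rho$ is smooth and vanishes on the diagonal together with its derivatives of order at most $l$.

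Multiply by $E(x-w)$ and integrate against $\nu$. For $u=(QE)*\nu$ we obtain
$$u(x)=\sum_ia_i(x)\,\big(E*(R_i\nu)\big)(x)+\int\rho(x,w)E(x-w)\,d\nu(w).$$
By Proposition 1.4(c), $u$ is of class $C^l$ on $V$, and the last integral is of class $C^{l+1}$. By (2.4), $u$ agrees on $K$ near $0$ with a $C^{l+1}$ function $\tilde u$. By Lemma 2.1, the derivatives of $u$ and $\tilde u$ up to order $l$ also agree there.

Let $\kappa=P(\partial)(QE)$, with $P$ homogeneous of degree $l-1$. Then $\kappa*\nu=P(\partial)u$ has the same value and gradient as the $C^2$ function $P(\partial)\tilde u$ at the points of $K$ near $0$. So the contribution of $\nu$ to $T_\kappa(y)$ is $O(|y|^2)$ for $y\in K$ near $0$. The contribution of $\mu-\nu$ is also $O(|y|^2)$, by the bound on the second derivatives of $\kappa$. Thus
$$T_\kappa(y)=O(|y|^2)\quad\text{as }y\to0,\ y\in K. \tag{2.5}$$
By linearity this holds uniformly on bounded subsets of $\mathcal K_l$.

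Now take any $y\in K$. Make the change of variable $w\mapsto\Lambda^jw$ and use (2.3). Linear functions have zero Taylor remainder, and $\delta+3-n=1+\alpha$. Hence
$$T_\kappa(y)=\lambda^{j(1+\alpha)}\,T_{\kappa\circ O^j}(\Lambda^{-j}y).$$
The kernels $\kappa\circ O^j$ stay in a bounded subset of $\mathcal K_l$. By (2.5) the right-hand side is $O(\lambda^{j(\alpha-1)})$, which tends to zero. Lemma 2.4 is proved. $\square$

### 2.5. Squeezing along a chord. Proof of Lemma 2.5

Fix $y\in K\setminus\{0\}$. Choose orthonormal coordinates $w=(w_1,w')$ with $y=|y|e_1$. For $t>0$ set
$$A_tw=(tw_1,w'),\qquad E_t=t\,E\circ A_t,$$
$$\tau_t(x)=\int\big(E_t(x-w)-E_t(-w)\big)\,d\mu(w),\qquad\Theta(t)=\int_0^{|y|}\tau_t(\xi e_1)\,d\xi .$$
By (2.1), $\Theta(1)$ is the integral of $\tau$ over $[0,y]$.

**Claim 4.** *The function $\Theta$ is constant.*

**Proof.** For complex $t$ with $|\arg t|<\pi/8$, the number $t^2w_1^2+|w'|^2$ lies in the right half-plane. Its modulus is comparable to $|w|^2$, locally uniformly in $t$. So $E_t$ is holomorphic in $t$, and the estimates in the proof of Proposition 1.4(b) hold for $E_t$ locally uniformly. Hence $\Theta$ is holomorphic in this sector and may be differentiated under the integral signs.

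We have $\partial_tE_t=\partial_1\big(w_1E(A_tw)\big)$. Therefore, for $j\ge0$,
$$\partial_t^{\,j+1}E_t\big|_{t=1}=\partial_1\kappa_j,\qquad\kappa_j=w_1^{\,j+1}\partial_1^{\,j}E .$$
By the Leibniz rule and induction, $\kappa_j$ is a linear combination of the kernels $\partial_1^{\,i}(w_1^{\,i+1}E)$, $0\le i\le j$. Since $e_1\in V$, their restrictions to $V$ belong to $\mathcal K_{i+1}$. Lemma 2.4 now gives
$$\Theta^{(j+1)}(1)=\int_0^{|y|}\partial_1T_{\kappa_j}(\xi e_1)\,d\xi=T_{\kappa_j}(y)-T_{\kappa_j}(0)=0$$
for all $j\ge0$. $\square$

**Claim 5.** *$\Theta(t)\to0$ as $t\to0^+$.*

**Proof.** Let $0<t\le1$ and $\nu_t=t\,(A_t)_*\mu$. The preimage under $A_t$ of a ball of radius $r$ is covered by at most $C/t$ balls of radius $r$. So $\nu_t(B(x,r))\le Cr^\delta$, with $C$ independent of $t$. Moreover,
$$\tau_t(x)=\int\big(E(A_tx-w)-E(-w)\big)\,d\nu_t(w).$$
Proposition 1.4(b) gives $|\tau_t(\xi e_1)|\le C(t\xi)^\alpha$. $\square$

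The two claims show that $\Theta(1)=0$. Since $\tau$ is continuous and nonnegative, it vanishes on $[0,y]$. By (2.2), $[0,y]\subset K$. This proves Lemma 2.5 and completes the proof of Theorem 1.9. $\square$

## 3. Leaves of codimension at most one. Proof of Theorem 1.10

In this range the drop of dimension is essentially contained in [Az]. We give a direct proof by arguments that are standard in free boundary problems. Let $\tau$ be an equilibrium potential.

**Case 1: $\alpha>1$.** Choose $x$ with $\tau(x)>0$, and let $y$ be a point of $K$ nearest to $x$. Harnack's inequality in $B(x,|x-y|)$ gives $\tau(z)\ge c|z-y|$ on the segment $[x,y]$. This contradicts (1.6) as $z\to y$.

**Case 2: $\alpha=1$.** By (1.6) and interior gradient estimates, $\tau$ is Lipschitz. Put $M=\sup_{\mathbb R^n\setminus K}|\nabla\tau|>0$. Choose $x_j\notin K$ with $|\nabla\tau(x_j)|\to M$, and let $r_j=\operatorname{dist}(x_j,K)$.

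Along a subsequence, the sets $(K-x_j)/r_j$ converge locally to an $(n-1)$-regular set $K_\infty$ that omits $0$. The functions $\tau(x_j+r_jx)/r_j$ converge locally uniformly to a function $\tau_\infty\ge0$. It vanishes on $K_\infty$ and is harmonic elsewhere.

Off $K_\infty$ we have $|\nabla\tau_\infty|\le M$, with equality at $0$. By the maximum principle, $\tau_\infty$ is a nonconstant affine function on the component of $\mathbb R^n\setminus K_\infty$ containing $0$. It is positive there and zero on the boundary. So this component is a half-space, and $K_\infty$ contains a hyperplane $\Pi$.

By the density theorem, almost every $z\in\Pi$ satisfies
$$\mathcal H^{n-1}\big((K_\infty\setminus\Pi)\cap B(z,r)\big)=o(r^{n-1})\quad\text{as }r\to0 .$$
By the lower regularity bound, the dilations of $K_\infty$ about such a point converge to $\Pi$. A diagonal argument gives similarities $S_j$ with $S_j(K)\to\Pi$.

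Apply (1.3) to $S_j(K)$ in unit balls whose centers tend to $z$, and pass to a limit. We obtain a conformal map $g$ of $B$ with $g^{-1}(\Pi)=K\cap B$. Theorem 1.10 is proved. $\square$

## 4. The drop of dimension. Proof of Theorem 1.11

### 4.1. The plan of the proof of Theorem 1.11

We show that harmonic measure differs from Hausdorff measure by a definite amount at every place and every small scale. The passage from this to a dimension bound is Bourgain's square root argument [Bo], as used in [Ba], [Az] and [T].

Put $m=\mathcal H^\delta|_J$. By [KRS], there are $q\in(0,1)$ and nested finite Borel partitions $\mathcal Q_j$, $j\ge0$, of $J$ with the following property. Each cell $Q\in\mathcal Q_j$ contains a point $x_Q$ such that
$$J\cap B(x_Q,c_1q^j)\subset Q\subset B(x_Q,C_1q^j),$$
where $0<c_1\le1\le C_1$ are constants. In particular, $m(Q)$ is comparable to $q^{j\delta}$.

**Lemma 4.1.** *Suppose that the leaf has no equilibrium potential. Then there is an integer $N\ge2$ with the following property. Let $\omega$ be the harmonic measure of a component of $\mathbb R^n\setminus J$ with pole $p$. If $q^j<\min(\operatorname{dist}(p,J),\operatorname{diam}J)$ and $Q\in\mathcal Q_j$, then*
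$$\sum_{Q'\in\mathcal Q_{j+N},\ Q'\subset Q}\sqrt{\omega(Q')m(Q')}\le\Big(1-\frac1N\Big)\sqrt{\omega(Q)m(Q)}. \tag{4.1}$$

**Proof of Theorem 1.11 modulo Lemma 4.1.** Put $\theta=1-1/N$ and fix a large $j_0$. Iterating (4.1) gives
$$\sum_{Q\in\mathcal Q_{j_0+kN}}\sqrt{\omega(Q)m(Q)}\le C\theta^k .$$
Call a cell of this partition *light* if $\omega(Q)\le\theta^{-k}m(Q)$, and *heavy* otherwise. The light cells have total harmonic measure at most $C\theta^{k/2}$. By the Borel–Cantelli lemma, $\omega$-almost every point of $J$ lies in a heavy cell for all large $k$.

The heavy cells have total $m$-measure at most $\theta^k$. So there are at most $C\theta^kq^{-kN\delta}$ of them, each of diameter at most $Cq^{kN}$. Hence $\omega$ is carried by a countable union of sets of upper box dimension at most $\delta-\eta$, where
$$\eta=\frac{\ln\theta}{N\ln q}>0.\qquad\square$$

### 4.2. Blow-ups of the Green function. Proof of Lemma 4.1

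Suppose that for each $N\ge2$ inequality (4.1) fails for some $\omega$, $j$ and $Q$, all depending on $N$. We construct an equilibrium potential.

Failure of (4.1) implies $\omega(Q)>0$. By the Cauchy–Schwarz inequality it also implies
$$\sum_{Q'}\Big|\frac{\omega(Q')}{\omega(Q)}-\frac{m(Q')}{m(Q)}\Big|\le2\sqrt{2/N}. \tag{4.2}$$

Let $S_N$ be a similarity sending $B(x_Q,c_1q^j)$ to the unit ball $\mathbb B$. Put $m_N=\mathcal H^\delta|_{S_N(J)}$. Let $G$ be the Green function corresponding to $\omega$. Let $u_N$ be the multiple of $G\circ S_N^{-1}$ whose Laplacian gives $S_N(Q)$ the same mass as $m_N$ does.

On $\mathbb B$ the function $u_N$ is nonnegative and subharmonic, and it vanishes on $S_N(J)$. The masses $m_N(S_N(Q))$ are bounded, and the diameters of the cells $S_N(Q')$ tend to zero. So (4.2) gives
$$\Delta u_N-m_N\to0\quad\text{weakly in }\mathbb B .$$

By (1.1), there are conformal maps $\psi_N:D\to\mathbb B$ with $\psi_N^{-1}(S_N(J))=J\cap D$ and $|\psi_N'(a_0)|\ge c$. Pass to a subsequence converging to a conformal map $\psi$, and put $X=\psi(J\cap D)$. By the transformation rule for Hausdorff measure, $m_N\to\mathcal H^\delta|_X$ weakly in $\psi(D)$. The same then holds for $\Delta u_N$.

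For $x\in X$ near $\psi(a)$ and small $r$, Proposition 1.4(a) now gives
$$\limsup_{N\to\infty}\ \sup_{B(x,r)}u_N\le Cr^\alpha. \tag{4.3}$$
In particular, the $u_N$ are uniformly bounded near $\psi(a)$. A subsequence converges there in $L^1_{\rm loc}$ to a subharmonic function $u\ge0$ with $\Delta u=\mathcal H^\delta|_X$. This function is continuous, and it vanishes on $X$ by (4.3).

It remains to pass to the leaf. By (1.2), a positive multiple $v$ of $(\psi\circ\phi^{-1})^\#u$ satisfies, near $0$,
$$v\ge0,\qquad v|_K=0,\qquad\Delta v=R\mu,$$
where $R$ is continuous and $R(0)=1$. The functions $v_k=\lambda^{k\alpha}\,v\circ\Lambda^{-k}$ are defined on balls exhausting $\mathbb R^n$, and
$$\Delta v_k=(R\circ\Lambda^{-k})\,\mu\to\mu .$$
By Proposition 1.4(a), on each fixed ball $0\le v_k\le C\operatorname{dist}(\cdot,K)^\alpha$ for large $k$. A subsequence converges in $L^1_{\rm loc}$ to a subharmonic function $\tau$ with $\Delta\tau=\mu$. It is continuous and satisfies the same bounds, so it is an equilibrium potential. This contradiction proves Lemma 4.1, and with it Theorems 1.11 and 1.6. $\square$
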